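\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{\bfseries Thermodynamic limit of the Lyapunov spectrum for\\ products of local random matrices and noisy lattice maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Ruelle asked whether the Lyapunov exponents of a spatially extended system have a limiting distribution when the volume tends to infinity. We prove that they do for scalar finite-range lattice systems with continuous on-site randomness, in every dimension, whenever the coefficients have an ergodic infinite-volume limit. Neither independence nor weak coupling is assumed. The result covers the Anderson model on wide bars at every energy, products of band matrices, and nonlinear lattice maps with arbitrarily weak noise. For periodic boundaries the limits of large time and large volume commute; for open boundaries the spectrum is given by a variational formula. The derivation is based on the eigenvalues of the product matrix, whose moduli are shown to obey the same law when time and volume diverge at arbitrary rates.
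\end{abstract}

\section{Introduction}
\label{sec:intro}

Long products of sparse random matrices describe the growth of perturbations in spatially extended chaotic systems and the propagation of waves along disordered wires~\cite{CPV}. In both settings the matrix dimension is proportional to the number $N$ of sites, and each factor couples nearby sites only. At fixed $N$ the Lyapunov exponents exist by the theorems of Furstenberg--Kesten and Oseledec~\cite{FK,Oseledec}, but these theorems give no information about the dependence on $N$.

In 1982 Ruelle~\cite{Ruelle} raised the question of whether the exponents have a limiting distribution for $N\to\infty$. This property underlies the notion of extensive chaos, in which entropy and attractor dimension are proportional to the volume. It has been observed numerically for oscillator chains~\cite{LPR}, products of local symplectic matrices~\cite{PV}, coupled map lattices~\cite{Kaneko}, the Anderson model~\cite{PA} and band matrices~\cite{KPI}.

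The rigorous results known to us are of three kinds. First, there are mean-field and solvable models, notably the triangle law of Newman and Isopi~\cite{Newman,IN}; see~\cite{Grabsch} for a recent multichannel example. Second, one may follow Sinai~\cite{Sinai} and let the volume diverge \emph{before} the time. This is easier, but it does not determine the Lyapunov exponents of any finite system. Third, for the Anderson model the Thouless formula expresses the sum of all positive exponents through the density of states~\cite{CS,BGV}, and there are weak-disorder expansions at fixed width~\cite{SB}. We know of no earlier proof that the limiting spectrum exists even for the Anderson model on a strip. The obstacle is that cancellations in the product could accumulate over times much longer than the size of the system.

Our starting point is the work of Ipsen~\cite{Ipsen} on products of Ginibre matrices, which extends that of Akemann, Burda and Kieburg~\cite{ABK}. There the Lyapunov exponents are read off from the \emph{eigenvalues} of the product, i.e.\ from the stability exponents of~\cite{GSO}. A determinant is expanded, its off-diagonal terms are dominated by the diagonal ones, and a permanent is left, in which nothing can cancel. Local models have no explicit joint density, but we show that both steps survive for the characteristic polynomial. The domination of the off-diagonal terms now comes from Gurvits' method for bounding permanents~\cite{Gurvits}.

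We use this to answer four questions for systems with continuous on-site randomness: (i) Does the limiting spectrum exist? (ii) Do the limits of large time and large volume commute? (iii) How do the boundary conditions enter? (iv) Do eigenvalues and singular values give the same answer? Noiseless dynamics and discrete disorder are not covered.

Section~\ref{sec:results} introduces the models and states the results. An upper bound is derived in section~\ref{sec:upper}, and the matching lower bounds for periodic and open boundaries in sections~\ref{sec:periodic} and~\ref{sec:open}. Section~\ref{sec:maps} treats nonlinear lattice maps, and section~\ref{sec:conclusion} lists some remaining problems. The facts about determinants that we need are collected in an appendix.

\section{Background and main statements}
\label{sec:results}

Let $d\geq1$, $\Lambda=\{1,\ldots,L\}^d$ and $N=L^d$. Points of space-time are written $r=(r_0,x)\in\Z^{1+d}$, and $e_0,e_1,\ldots,e_d$ are the unit vectors, with $e_0$ pointing in the time direction. Fix $m\geq1$ and a finite set $\cS\subset\{1,\ldots,m\}\times\Z^d$ containing $e_0$ and $e_0\pm e_i$ for $i=1,\ldots,d$. Linearising a lattice map along a trajectory gives a recursion
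\begin{equation}
\psi(r)=\sum_{v\in\cS}a_r(v)\,\psi(r-v),\qquad r\in\Z\times\Lambda,
\label{recursion}
\end{equation}
with random real or complex coefficients, whose law may depend on $L$. For \emph{periodic} boundaries $x$ is read modulo $L$. For \emph{open} boundaries the terms with $r-v\notin\Z\times\Lambda$ are dropped. The last $m$ time layers of $\psi$ are advanced by an $mN\times mN$ companion matrix $X_t$, and we put
\[
Y(t)=X_tX_{t-1}\cdots X_1.
\]
Let $\sigma_k(t)$ and $z_k(t)$ be the singular values and the eigenvalues of $Y(t)$, ordered by decreasing modulus. The finite-time, stability and Lyapunov exponents are, respectively,
\begin{equation}
\gamma_k(t)=\frac{\log\sigma_k(t)}{t},\qquad
\lambda_k(t)=\frac{\log|z_k(t)|}{t},\qquad
\mu_k=\lim_{t\to\infty}\gamma_k(t)\in[-\infty,\infty).
\end{equation}

We make three assumptions, with constants $C\geq1$ and $\tau\in(0,1]$ that do not depend on $L$, $r$ or $\epsilon>0$.
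\begin{itemize}
\item[(A1)] \emph{Regularity.} The field $a$ is stationary in time, $|a_r(v)|\leq C$, and $\Prob(|a_r(v)|\leq\epsilon)\leq C\epsilon^\tau$.
\item[(A2)] \emph{Infinite-volume state.} Seen from a uniformly chosen site of $\Lambda$, the field $a$ converges in finite-dimensional distributions, as $L\to\infty$, to a field that is stationary and ergodic under $\Z^{1+d}$.
\item[(A3)] \emph{On-site randomness.} There are random variables $V_r$ and $b_r(v)$, bounded by $C$, such that
\[
a_r(v)=b_r(v)+V_r\,\delta_{v,e_0}\ \ \text{for all }r,v\qquad\text{or}\qquad a_r(v)=V_r\,b_r(v)\ \ \text{for all }r,v.
\]
We call these the additive and the multiplicative case. Moreover, $\Prob(|V_r-\zeta|\leq\epsilon)\leq C\epsilon^\tau$ whenever $\zeta$ is a measurable function of $b$ and $(V_{r'})_{r'\neq r}$.
\end{itemize}
By (A1) the $\mu_k$ exist almost surely; they may be random. Assumption (A2) is the premise of Ruelle's question, namely that the state of the system has a thermodynamic limit. Assumption (A3) says that $V_r$ cannot be predicted exactly from the other variables. It allows strong and long-ranged dependence.

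The answer is expressed through the opposite order of limits. For a matrix $A$ put
\[
\Phi(A)=\sum_k\log^+\sigma_k(A).
\]
A \emph{block} is a translate of $Q=\{1,\ldots,T\}\times\{1,\ldots,\ell\}^d$. For $q=(s,p)\in\R\times\R^d$, a superscript $q$ means that $a_r(v)$ is replaced by $e^{-q\cdot v}a_r(v)$. Let $Y^q_Q$ be the product matrix of this tilted recursion inside $Q$, with open boundaries. Define
\begin{equation}
\phi_{T,\ell}(q)=\frac{\E_\infty\Phi(Y^q_Q)}{|Q|},\qquad
R(q)=\lim_{T\to\infty}\lim_{\ell\to\infty}\phi_{T,\ell}(q),
\label{Rdef}
\end{equation}
where $\E_\infty$ refers to the infinite-volume field. We will see that $R$ exists and is finite and convex. Put
\begin{equation}
R_*(s)=\begin{cases}R(s,0)&\text{for periodic boundaries},\\ \inf_{p\in\R^d}R(s,p)&\text{for open boundaries}.\end{cases}
\label{Rstar}
\end{equation}
Tilting in both space and time goes back to the heuristic entropy potential of Lepri, Politi and Torcini~\cite{LPT}. A minimisation over spatial tilts was proposed for non-Hermitian lattice Hamiltonians with open boundaries in~\cite{WSW}.

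\begin{theorem}\label{main}
Assume (A1)--(A3). For every $s\in\R$,
\begin{equation}
\frac1N\sum_{k=1}^{mN}(\mu_k-s)^+\longrightarrow R_*(s)\qquad\text{in mean as }L\to\infty.
\label{limit}
\end{equation}
The same holds with $\lambda_k(t)$ in place of $\mu_k$ when $L,t\to\infty$ at arbitrary rates. It also holds with $\gamma_k(t)$ when $L,t\to\infty$, provided that $t/L\to\infty$ in the open case.
\end{theorem}

Both sides of~\eqref{limit} are convex in $s$, so their derivatives converge too. Thus
\begin{equation}
\frac1N\,\#\{k:\mu_k>s\}\longrightarrow-R_*'(s)
\end{equation}
in probability, wherever $R_*$ is differentiable. This is the limiting distribution. Equivalently, $\mu_{\lceil\alpha N\rceil}$ has a deterministic limit in $[-\infty,\infty)$ for all but countably many $\alpha\in(0,m)$. The case $s=0$ of~\eqref{limit} says that the sum of the positive exponents has a limit per site.

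If the infinite-volume law is invariant under $x\mapsto-x$, then $R$ is even and convex in $p$, and the two boundary conditions give the same spectrum. In general they do not. For example, let $d=m=1$, $\cS=\{e_0,e_0\pm e_1\}$ and $a_r(e_0+e_1)=1$, and let the other coefficients be of a small order $\delta$. With periodic boundaries $X_t$ is a unitary shift up to $O(\delta)$. With open boundaries a fixed diagonal conjugation reduces its norm to $O(\sqrt\delta)$.

We now turn to examples. In the nonlinear ones the boundaries are periodic, $K$ is a finitely supported real function on $\Z^d$ that is non-zero at the origin and its neighbours, and $(\xi_r)$, $(\eta_r)$ are independent i.i.d.\ families of bounded variables with bounded densities. We consider the Markov chains
\begin{subequations}\label{maps}
\begin{align}
u_t(x)&=\sum_yK(y)\,u_{t-1}(x-y)+f(u_{t-1}(x))-u_{t-2}(x)+\xi_{(t,x)}\pmod 1,\label{map-a}\\
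u_t(x)&=\sum_yK(y)\,f(u_{t-1}(x-y))+\xi_{(t,x)},\label{map-b}\\
u(r)&=F\big((u(r-v))_{v\in\cS}\big)+\eta_r\,u(r-e_0)+\xi_r.\label{map-c}
\end{align}
\end{subequations}

\begin{corollary}\label{examples}
The Lyapunov spectrum has a deterministic thermodynamic limit in the following cases.
\begin{itemize}
\item[(a)] The Anderson model on $\Z\times\Lambda$ at any energy, with a bounded i.i.d.\ potential whose distribution function is H\"older continuous. Likewise, products of independent band matrices of fixed bandwidth with i.i.d.\ entries of this kind.
\item[(b)] The lattice of standard maps~\eqref{map-a} with the invariant Lebesgue measure, for any integer-valued $K$ and any non-constant, real analytic, $1$-periodic $f$.
\item[(c)] Any stationary solutions of~\eqref{map-b} or~\eqref{map-c} that take values in a fixed compact interval $U$ and converge to an ergodic field as in (A2). Here $f$ is real analytic near $U$ and not affine, and $F$ is real analytic near $U^{\cS}$ and depends on each of its arguments.
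\end{itemize}
\end{corollary}

The noise may be arbitrarily weak. Equation~\eqref{map-b} includes the diffusively coupled logistic lattice.

Assumption (A3) cannot simply be omitted. On a ring, let $X_t=V_tK$, where $K$ is convolution with $(1,3,1)$. For odd $L$ take $V_t=1$. For even $L$ take $V_t=\mathrm{diag}((-1)^x)$ when $t$ lies in a uniformly chosen residue class modulo $L$, and $V_t=1$ otherwise. Then (A1) and (A2) hold. The sign pattern exchanges the Fourier modes $\vartheta$ and $\vartheta+\pi$. Hence the exponents are $\log(3+2\cos\vartheta)$ for odd $L$ and $\frac12\log(9-4\cos^2\vartheta)$ for even $L$, with $\vartheta\in2\pi\Z/L$, and there is no limit.

\section{Derivation of the upper bound}
\label{sec:upper}

From now on $C$ denotes constants that may change from line to line, and subscripts indicate additional dependence. We write $\cS_0=\cS\cup\{0\}$, $\rho=\max_{v\in\cS}|v|_\infty$ and $n=tN$.

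We first reduce the problem. Tilting by $(s,0)$ preserves (A1)--(A3) and shifts the argument of $R$. It turns $Y(t)$ into $e^{-st}Y(t)$, up to a diagonal conjugation that changes $\Phi$ by $O(N)$. So we may take $s=0$. Next, at fixed $L$ the quantity $\Phi(Y(t))/n$ converges boundedly to $N^{-1}\sum\mu_k^+$. So~\eqref{limit} follows from the statement on $\gamma_k(t)$ by letting $t$ grow fast enough with $L$. It remains to study, along an arbitrary sequence with $L,t\to\infty$, the two sides of Weyl's inequality
\begin{equation}
\cZ\equiv\sum_k\log^+|z_k(t)|\ \leq\ \Phi(Y(t)).
\label{weyl}
\end{equation}

Lay a grid of cubes of side $\ell$ over $\Lambda$. Delete all coefficients that join different cubes, and all rows that belong to incomplete cubes. This changes each $X^q_t$ by a matrix of rank at most $CN(1/\ell+\ell/L)$, and a product of $T$ factors by at most $T$ times this rank. All these products have norm at most $e^{C_qT}$. Using~\eqref{rank} and averaging over the position of the grid, we get
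\begin{equation}
\Big|\Phi(Y^q(T))-\ell^{-d}\sum_x\Phi\big(Y^q_{Q+(0,x)}\big)\Big|\leq C_qT^2N\Big(\frac1\ell+\frac\ell L\Big),
\label{cut}
\end{equation}
where the sum is over the translates that fit into $\Lambda$. By (A2), every limit point of $\E\Phi(Y^q(T))/TN$ as $L\to\infty$ lies within $C_qT/\ell$ of $\phi_{T,\ell}(q)$, for every $\ell$. Hence this sequence has a limit $\phi_T(q)$, and $|\phi_T-\phi_{T,\ell}|\leq C_qT/\ell$. By~\eqref{subadd} and stationarity, $T\phi_T(q)$ is subadditive. Therefore $R$ exists, and
\begin{equation}
\phi_{T,\ell}(q)\longrightarrow R(q)\qquad\text{whenever }T\to\infty\text{ and }\ell/T\to\infty.
\label{joint}
\end{equation}
By~\eqref{maxminor} and~\eqref{minors}, $\Phi(Y^q_Q)$ differs by at most $m\ell^d\log2$ from a maximum of affine functions of $q$. Thus $R$ is convex. Hadamard's inequality, applied to the right hand side of~\eqref{minors}, gives
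\begin{equation}
0\leq R(q)\leq C+\max_{v\in\cS_0}(-q\cdot v).
\label{growth}
\end{equation}

Now split $Y^q(t)$ into products of length $T$, average over the position of the splitting, and use~\eqref{cut}:
\begin{equation}
\frac{\Phi(Y^q(t))}{n}\leq\frac1n\sum_r\frac{\Phi(Y^q_{Q+r})}{|Q|}+C_qT\Big(\frac1t+\frac1\ell+\frac\ell L\Big).
\end{equation}
The first term is the space-time average of a bounded continuous local function of $a$. It converges in mean to $\phi_{T,\ell}(q)$. Indeed, up to $o(1)$ we may replace the function by its average over a large fixed box; then we apply (A2) and the mean ergodic theorem. Letting $\ell$ and then $T$ tend to infinity, we find
\begin{equation}
\E\big(\Phi(Y^q(t))/n-R(q)\big)^+\longrightarrow0.
\label{upper}
\end{equation}

For periodic boundaries we take $q=0$. For open boundaries $Y^{(0,p)}(t)$ is conjugate to $Y(t)$ by $\mathrm{diag}(e^{-p\cdot x})$. Hence $\cZ\leq\Phi(Y^{(0,p)}(t))$ and $\Phi(Y(t))\leq\Phi(Y^{(0,p)}(t))+C|p|LN$ for every $p$. In both cases~\eqref{upper} shows that the excess over $R_*(0)$ tends to zero in mean, under the conditions of theorem~\ref{main}. In view of~\eqref{weyl}, the theorem will follow from
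\begin{equation}
\liminf\E\cZ/n\geq R_*(0).
\label{goal}
\end{equation}

\section{Derivation for periodic boundaries}
\label{sec:periodic}

We prove~\eqref{goal} in five steps. Spatial periodicity is used only in the fourth.

\paragraph{Eigenvalues and diagonal minors.}
Close the time interval $\{1,\ldots,t\}$ into a circle and put $\Omega=(\Z/t\Z)\times\Lambda$, so that $|\Omega|=n$. Let $\theta$ be uniform on $[0,2\pi)$ and independent of everything else. Define a matrix $H$ on $\Omega$ whose non-zero entries are
\begin{equation}
H(r,r)=1,\qquad H(r,r-v)=-e^{i\theta v_0/t}a_r(v)\quad(v\in\cS).
\label{Hdef}
\end{equation}
By~\eqref{duality} and Jensen's formula,
\begin{equation}
\E\log|\det H|=\E\log|\det(1-e^{i\theta}Y(t))|=\E\cZ.
\label{jensen}
\end{equation}
This use of Jensen's formula is due to Molinari~\cite{Molinari}.

Put $w=e_0$ in the additive case and $w=0$ in the multiplicative case, and let $A(r,r')=H(r+w,r')$. Number the points of $\Omega$ by $1,\ldots,n$. Row $k$ of $A$ contains exactly one of the variables in (A3), which we now call $V_k$. Consider the vectors
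\[
P_k=\big(\epsilon^{|D|}\det A[D^c,D^c]\big)_{D\subset\{1,\ldots,k\}},\qquad 0<\epsilon\leq1.
\]
Here $A[I,J]$ is the submatrix with rows $I$ and columns $J$, and the empty determinant is $1$.

We have $P_{k-1}=\alpha+\beta V_k$ with vectors $\alpha,\beta$ that do not involve $V_k$. Up to a phase, deleting row and column $k$ extracts the coefficient of $V_k$ in the additive case, and sets $V_k=0$ in the multiplicative case. Hence, in the Euclidean norm,
\[
\|P_k\|\leq\|P_{k-1}\|+\epsilon\max(\|\alpha\|,\|\beta\|).
\]
Let $\zeta$ minimise $\|\alpha+\beta\zeta\|$, with $\zeta=0$ if $\beta=0$. Then $\|\beta\|\,|V_k-\zeta|\leq\|P_{k-1}\|$ and $\|\alpha\|\leq\|P_{k-1}\|+C\|\beta\|$, so that
\[
\|P_k\|\leq\|P_{k-1}\|\Big(1+\epsilon+\frac{C\epsilon}{|V_k-\zeta|}\Big).
\]
Assumption (A3), applied at fixed $\theta$, gives $\E|V_k-\zeta|^{-\tau/2}\leq C$. Since $\log(1+x)\leq Cx^{\tau/2}$ for $x\geq0$, the logarithm of the bracket has expectation at most $C\epsilon^{\tau/2}$. Summing over $k$ and using~\eqref{jensen}, we obtain
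\begin{equation}
\frac12\,\E\log\sum_I\epsilon^{2(n-|I|)}|\det A[I,I]|^2\leq\E\cZ+Cn\epsilon^{\tau/2}.
\label{diagonal}
\end{equation}

\paragraph{Off-diagonal minors.}
For a real function $h$ and a finite set $I$, write $h(I)=\sum_{r\in I}h(r)$. Lemma~\ref{gurvits} in the appendix says that the positive sum in~\eqref{diagonal} dominates all minors of $A$, once $A$ is conjugated by a suitable diagonal matrix $e^h$. We pick a near-minimiser in that lemma measurably from a countable dense set. This gives a random function $h$ on $\Omega$ and a random variable $\Xi$ such that, for all $I,J\subset\Omega$ of equal size,
\begin{gather}
\log|\det H[I,J]|+h(I-w)-h(J)\leq\Xi+2(n-|I|)\log(1/\epsilon),\label{gauge}\\
\E\,\Xi\leq\E\cZ+Cn\epsilon^{\tau/2}+1.\label{Xi}
\end{gather}
We keep $\epsilon$ fixed until the end. The function $h$ depends on all the coefficients in an unknown way. The remaining task is to show that no such function can make the left hand side of~\eqref{gauge} small for every large minor.

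\paragraph{A bound on the increments.}
Put $\kappa_r=\sum_{v\in\cS}\log^+(1/|a_r(v)|)$. By (A1) these variables have uniformly bounded second moments. Fix $v\in\cS_0$, and divide the points $r$ with $r-v\in\Omega$ into a bounded number of classes whose members are more than $2\rho$ apart. Let $I$ consist of the points of one class at which $h(r-w)>h(r-v)$. The matrix $H[I,I-v]$ has one non-zero entry in each row and column, so~\eqref{gauge} gives
\[
\sum_{r\in I}\big(h(r-w)-h(r-v)\big)\leq\Xi+2n\log(1/\epsilon)+\sum_r\kappa_r.
\]
Since $\cZ\leq Cn$, it follows that $\E\sum_r(h(r-w)-h(r-v))^+\leq C_\epsilon n$.

First choose $v$ such that $\{v,w\}=\{0,e_0\}$. The increments in time sum to zero around the circle, so the bound on their positive parts is also a bound on their absolute values. Then the choices $v=e_0\pm e_i$ control both signs of the increments in space. Altogether,
\begin{equation}
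\E\sum_{r\sim r'}|h(r)-h(r')|\leq C_\epsilon n,
\label{gradient}
\end{equation}
where the sum is over nearest neighbours in $\Omega$.

\paragraph{Reduction to one block.}
Since $R$ is finite and convex, there is a vector $\bar v\in\R^{1+d}$ with
\begin{equation}
R(q)+q\cdot\bar v\geq R_*(0)\qquad\text{for all }q.
\label{support}
\end{equation}
By~\eqref{growth}, $\bar v$ lies in the convex hull of $\cS_0$. Write $\bar v=\sum_v\pi_vv$, where $\pi$ is a probability vector carried by the extreme points of this hull. For a block $Q$ define
\begin{equation}
\cE(Q;h)=\max_{|J|=|Q|}\big[\log|\det H[Q,J]|-h(J)\big]+\sum_v\pi_v\,h(Q-v).
\label{excess}
\end{equation}
Only sets $J$ inside the $\rho$-neighbourhood $Q^*$ of $Q$ contribute. For $L$ and $t$ large, the phases in~\eqref{Hdef} can be removed on $Q^*$ by a diagonal unitary conjugation. Thus $\cE(Q;h)$ depends only on the coefficients in $Q$ and the increments of $h$ in $Q^*$. The maximum is at least the $\pi$-average over the choices $J=Q-v$, so~\eqref{extreme} yields
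\begin{equation}
\cE(Q;h)\geq-\sum_{r\in Q}\kappa_r\qquad\text{for every }h.
\label{floor}
\end{equation}
This uniform bound is what makes rare large jumps of $h$ harmless.

Choose a set $\cP\subset\Omega$ of $(1-o(1))n/|Q^*|$ points such that the boxes $Q^*+r$, $r\in\cP$, are disjoint. In~\eqref{gauge}, let $I$ be the union of the blocks $Q+r$ and $J$ the union of their maximisers in~\eqref{excess}. The minor factorises over the blocks, and we obtain
\begin{equation}
\sum_{r\in\cP}\Big[\cE(Q+r;h)+\sum_{r'\in Q+r}\Delta(r')\Big]\leq\Xi+2(n-|Q||\cP|)\log(1/\epsilon),
\label{tiling}
\end{equation}
where
\[
\Delta(r)=h(r-w)-\sum_v\pi_v\,h(r-v).
\]
Average~\eqref{tiling} over all translates of $\cP$ in the torus $\Omega$. The terms with $\Delta$ disappear, because $\sum_{r\in\Omega}\Delta(r)=0$. If $r_*$ is an independent uniform point of $\Omega$, then~\eqref{Xi} gives
\begin{equation}
\frac{\E\cZ}{n}\geq\frac{1-o(1)}{|Q^*|}\,\E\,\cE(Q+r_*;h)-2\Big(1-\frac{|Q|}{|Q^*|}\Big)\log\frac1\epsilon-C\epsilon^{\tau/2}-o(1).
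\label{oneblock}
\end{equation}

\paragraph{The infinite-volume limit.}
Pass to a subsequence along which $\E\cZ/n$ tends to its lower limit. By~\eqref{gradient} the fields $(a_{r_*+r},\,h(r_*+r)-h(r_*))_r$ are tight. Along a further subsequence they converge in law to a field $(a,h)$ on $\Z^{1+d}$ with $h(0)=0$. In this limit, $a$ and the increments of $h$ are jointly stationary, the increments are integrable, and $a$ has the ergodic law of (A2). We again write $\E_\infty$ for the expectation.

The function $\cE(Q;h)$ is continuous wherever the coefficients are non-zero. By~\eqref{floor}, Fatou's lemma and the uniform integrability of $\kappa_r$,
\[
\liminf\E\,\cE(Q+r_*;h)\geq\E_\infty\cE(Q;h)
\]
for every $Q$. It is therefore enough to find blocks with $T,\ell\to\infty$ and
\begin{equation}
\liminf\E_\infty\cE(Q;h)/|Q|\geq R_*(0).
\label{last}
\end{equation}
For such blocks $|Q|/|Q^*|\to1$, so~\eqref{oneblock} gives $\liminf\E\cZ/n\geq R_*(0)-C\epsilon^{\tau/2}$, and we may let $\epsilon\to0$.

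To prove~\eqref{last} we separate the slope of $h$ from a sublinear remainder, as is customary in stochastic homogenisation. By the ergodic theorem, $q_i=-\lim_{k\to\infty}h(ke_i)/k$ exists in mean for $i=0,\ldots,d$. A shift by a unit vector changes $h(ke_i)/k$ by $O(1/k)$ in mean, so the random vector $q$ is invariant under all shifts. Put $\tilde h(r)=h(r)+q\cdot r$. Joining $0$ to $r$ along the coordinate axes, we see that
\begin{equation}
\delta(k)\equiv\max_{|r|_\infty\leq k}\E_\infty|\tilde h(r)|=o(k).
\end{equation}

Furthermore, $q$ is \emph{independent} of $a$. Indeed, for bounded functions $g_1,g_2$, invariance of $q$ allows us to replace $g_2(a)$ in $\E_\infty[g_1(q)g_2(a)]$ by its average over the shifts in a large box. By ergodicity this average tends to $\E_\infty g_2(a)$.

Let $\ell\geq T\geq\max(m,\rho)$, and restrict the maximum in~\eqref{excess} to the sets $J$ that appear in~\eqref{minors}. These sets, and the sets $Q-v$, differ from $Q$ only inside a fixed boundary layer $\partial Q$ of at most $C\ell^d$ points. Inserting $h(r)=-q\cdot r+\tilde h(r)$ and using~\eqref{maxminor}, we find
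\[
\cE(Q;h)\geq\Phi(Y^q_Q)+|Q|\,q\cdot\bar v-m\ell^d\log2-2\sum_{r\in\partial Q}|\tilde h(r)|.
\]
By independence, the conditional expectation $G=\E_\infty[\cE(Q;h)\mid q]/|Q|$ therefore satisfies
\[
G\geq\phi_{T,\ell}(q)+q\cdot\bar v-G',\qquad G'\geq0,\qquad\E_\infty G'\leq C\,\frac{1+\delta(2\ell)}{T}.
\]
By~\eqref{floor} and independence, we also have $G\geq-C$.

Let $T\to\infty$, and let $\ell/T\to\infty$ so slowly that $\delta(2\ell)/T\to0$. Then~\eqref{joint} and~\eqref{support} show that $(R_*(0)-G)^+\to0$ in probability. This variable is bounded, so its expectation tends to zero too. This proves~\eqref{last}, and with it theorem~\ref{main} for periodic boundaries.

\section{Derivation for open boundaries}
\label{sec:open}

Only the reduction to one block has to be changed, since $\sum_r\Delta(r)$ now has boundary terms. The function $R_*(s)=\inf_pR(s,p)$ is finite and convex. If $-\bar v_0$ is a subgradient of it at $0$, then
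\[
R(s,p)\geq R_*(s)\geq R_*(0)-\bar v_0s.
\]
So~\eqref{support} holds with $\bar v=(\bar v_0,0)$, a vector \emph{without spatial component}. We define $\pi$ and $\cE$ from this vector as before.

Introduce a cutoff that does not depend on time,
\[
\chi(r_0,x)=\min\big\{1,\ \big(L^{-1/2}\,\mathrm{dist}(x,\Z^d\setminus\Lambda)-1\big)^+\big\}.
\]
It vanishes within distance $\sqrt L$ of the boundary, equals $1$ at all but $o(n)$ points, and has Lipschitz constant $L^{-1/2}$. Translate $\cP$ at random as if $\Omega$ were a torus. Keep only those of its points at which $\chi$ exceeds an independent uniform variable in $[0,1]$. The remaining blocks lie far from the boundary, so~\eqref{floor} and~\eqref{tiling} apply to them. A given point $r$ is among those kept with probability $\chi(r)|\cP|/n$.

After averaging, the terms with $\Delta$ in~\eqref{tiling} become
\begin{equation}
\frac{|\cP|}{n}\sum_r\tilde\chi(r)\Delta(r),\qquad\tilde\chi(r)=\sum_{r'\in Q}\chi(r-r').
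\label{drift}
\end{equation}
Write each difference $h(r-w)-h(r-v)$ as a sum of nearest-neighbour increments along a fixed path. In each term, replace $\tilde\chi(r)$ by the value of $\tilde\chi$ at the position of the increment. By~\eqref{gradient} the expected error is at most $C_{\epsilon,Q}\,nL^{-1/2}$. The sum in~\eqref{drift} has then become
\[
\sum_{i=0}^d(\bar v-w)_i\sum_r\tilde\chi(r)\big(h(r+e_i)-h(r)\big).
\]
The terms with $i\geq1$ vanish because $\bar v_i=w_i=0$. The term with $i=0$ vanishes on summing around the time circle. Hence~\eqref{drift} is $o(n)$ in mean.

It follows that~\eqref{oneblock} holds with $r_*$ distributed proportionally to $\chi$. This law is within $o(1)$ of the uniform one in total variation, so the last step of section~\ref{sec:periodic} applies unchanged. The proof of theorem~\ref{main} is complete.

\section{Derivation for noisy lattice maps}
\label{sec:maps}

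We now prove corollary~\ref{examples}. Part (a) is the additive case with independent coefficients, and (A1)--(A3) are immediate. For the Anderson model, $m=2$, $\cS=\{e_0,e_0\pm e_i,2e_0\}$, and $V_r$ is the energy minus the potential at $r-e_0$.

The linearisation of~\eqref{map-a} is additive, with $V_r=f'(u(r-e_0))$. The Jacobian of~\eqref{map-b} is $K\,\mathrm{diag}f'(u_{t-1})$, where $K$ acts by convolution. Regrouping the factors of the product does not change the Lyapunov exponents, and it gives the multiplicative case with $V_r=f'(u(r))$. In both models $b$ is deterministic.

To verify (A3), fix $r$. Let $\cN$ consist of $r$ and the points whose update rule involves $u(r)$. Condition on the field before time $r_0$, and on the noise at all points outside $\cN$ from time $r_0$ on. Since the noise is additive, the vector $(u(r'))_{r'\in\cN}$ has a bounded conditional density on $U^{\cN}$, where $U=\R/\Z$ for~\eqref{map-a}. Every value of $u$ outside $\cN$ is a function of the conditioning and of $(u(r'))_{r'\in\cN\setminus\{r\}}$. The same is then true of any predictor $\zeta$ of $f'(u(r))$ allowed in (A3). Integrating over $u(r)$ first, we get
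\[
\Prob\big(|f'(u(r))-\zeta|\leq\epsilon\big)\leq C\sup_c\,\mathrm{Leb}\{u\in U:|f'(u)-c|\leq\epsilon\}\leq C\epsilon^\tau
\]
for some $\tau>0$, because $f'$ is analytic and non-constant on a compact set. A constant $\zeta$ gives the last condition in (A1).

For~\eqref{map-c} we are in the additive case with $V_r=\eta_r$ and $b_r(v)=\partial_vF$. Condition on the field before time $r_0$, and on all noise from time $r_0$ on except $(\eta_r,\xi_r)$. The pair $(\eta_r,u(r))$ then has a bounded density, while $\zeta$ is a function of $u(r)$. Integrating over $\eta_r$ first gives (A3), and hence also (A1) for $v=e_0$. For $v\neq e_0$, the arguments of $\partial_vF$ have a bounded joint density. So (A1) follows from the standard power bound on the sublevel sets of a non-zero analytic function.

Assumption (A2) is a hypothesis in part (c). In part (b), each step preserves Lebesgue measure on the pairs $(u_t,u_{t-1})$. The field in a finite window is thus a function of finitely many independent uniform variables and noise variables. Its law does not depend on $L$ once $L$ is large, and windows far apart in space are independent. This gives convergence and ergodicity, and the corollary is proved.

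\section{Conclusions and outlook}
\label{sec:conclusion}

We have shown that continuous on-site randomness, however weak, makes the Lyapunov spectrum of a large lattice system a function of its infinite-volume state and its boundary conditions. The singular values over short times give an upper bound. The eigenvalues give the matching lower bound, through a sum of diagonal minors in which no cancellation occurs. In particular, the agreement between stability and Lyapunov exponents found for Ginibre products in~\cite{ABK,Ipsen} holds for these local models at the level of the limiting distribution.

Several problems remain. The proof does not apply to noiseless maps or to distributions with atoms, such as the Anderson--Bernoulli model. The example at the end of section~\ref{sec:results} shows that some substitute for (A3) would be needed. We have obtained no rate of convergence, and the limiting distribution does not determine single exponents such as the largest or the smallest positive one. It would also be natural to treat fields with several components and continuous time, in particular the stochastically forced fluid equations, which are closest to the setting of~\cite{Ruelle}.

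\appendix

\section{Determinant identities and inequalities}

\paragraph{The function $\Phi$.}
We have $\Phi(A)=\log\max_{k\geq0}\|\wedge^kA\|$. This formula and the interlacing of singular values give, for $M\times M$ matrices and $c\geq0$,
\begin{gather}
\Phi(AB)\leq\Phi(A)+\Phi(B),\label{subadd}\\
|\Phi(A)-\Phi(B)|\leq c\,\mathrm{rank}(A-B)\qquad\text{if }\|A\|,\|B\|\leq e^c,\label{rank}\\
0\leq\Phi(A)-\log\max_{|I|=|J|}|\det A[I,J]|\leq M\log2.\label{maxminor}
\end{gather}

\paragraph{Minors of $H$.}
Let $\mathcal X$ be the block cyclic matrix built from $X_1,\ldots,X_t$. In $1-e^{i\theta/t}\mathcal X$, the $m-1$ components that merely store earlier layers form a unipotent block, whose Schur complement is $H$. Hence
\begin{equation}
\det H=\det(1-e^{i\theta/t}\mathcal X)=\det(1-e^{i\theta}Y(t)).
\label{duality}
\end{equation}

Let $Q$ be a block with $T\geq m$. Let $Q^+$ be its last $m$ layers and $Q^-$ the $m$ layers that precede it. The matrix $H[Q,Q]$ is unipotent, and $-H[Q,Q]^{-1}H[Q,Q^-]$ maps initial data to the solution in $Q$. Up to phases, its rows in $Q^+$ form $Y_Q^0$. Tilting is conjugation by $e^{h_q}$, where $h_q(r)=-q\cdot r$. So for $S'\subset Q^+$ and $S\subset Q^-$ of equal size,
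\begin{equation}
|\det Y^q_Q[S',S]|=e^{h_q(Q)-h_q(J)}\,|\det H[Q,J]|,\qquad J=(Q\setminus S')\cup S.
\label{minors}
\end{equation}

If $v$ is an extreme point of the convex hull of $\cS_0$, then
\begin{equation}
|\det H[Q,Q-v]|=\prod_{r\in Q}|H(r,r-v)|.
\label{extreme}
\end{equation}
Indeed, a non-zero term of the determinant comes from a bijection $r\mapsto r-v(r)$ of $Q$ onto $Q-v$ with $v(r)\in\cS_0$. The $v(r)$ have mean $v$, so all of them equal $v$.

\paragraph{Domination by diagonal minors.}
The proof of the next lemma is Gurvits' induction~\cite{Gurvits} with a damping parameter added. Closely related inequalities for stable polynomials are due to Anari and Oveis Gharan~\cite{AO}.

\begin{lemma}\label{gurvits}
For every complex $n\times n$ matrix $A$ and $0<\epsilon\leq1$,
\[
\inf_{h\in\R^n}\sum_{|I|=|J|}\epsilon^{4(n-|I|)}e^{2h(I)-2h(J)}|\det A[I,J]|^2\leq(1+\epsilon)^n\sum_I\epsilon^{2(n-|I|)}|\det A[I,I]|^2.
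\]
\end{lemma}

\begin{proof}
Call a polynomial \emph{stable} if it vanishes identically or has no zero with all variables in the open upper half plane $\mathbb H$. We use two classical facts, see~\cite{Wagner}. By Hurwitz's theorem, stability is preserved under limits of bounded degree, and hence when variables are given real values. By the Grace--Walsh--Szeg\H o theorem, if $\alpha+\beta y+\gamma y^2$ has no zero in $\mathbb H$, then $\alpha+\beta(y'+y'')/2+\gamma y'y''\neq0$ for all $y',y''\in\mathbb H$.

With $D=\mathrm{diag}(y_1,\ldots,y_n)$, the Cauchy--Binet formula gives
\[
g(y)\equiv\det(\epsilon^2D+ADA^*)=\sum_{|I|=|J|}\epsilon^{2(n-|I|)}|\det A[I,J]|^2\prod_{k\notin I}y_k\prod_{k\in J}y_k.
\]
This polynomial has degree at most two in each variable. It is stable, since the matrix has positive definite imaginary part on $\mathbb H^n$.

Let $\mathcal T_k$ act on the $k$-th variable by
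\[
\alpha+\beta y_k+\gamma y_k^2\ \longmapsto\ \epsilon\alpha+\beta y_k+\epsilon\gamma y_k^2.
\]
Taking $y'=cy_k$ and $y''=y_k/c$, where $c>0$ solves $c+1/c=2/\epsilon$, shows that $\mathcal T_k$ preserves stability. Letting the damping parameter tend to zero shows that extracting the coefficient of $y_k$ preserves it as well.

Let $g_k$ be the coefficient of $y_1\cdots y_k$ in $\mathcal T_{k+1}\cdots\mathcal T_ng$, and put $c_k=\inf_{y>0}g_k/(y_{k+1}\cdots y_n)$. Fix positive $y_{k+1},\ldots,y_n$. Then $g_{k-1}=\epsilon\alpha+\beta y_k+\epsilon\gamma y_k^2$, where $\beta=g_k$ and $\alpha+\beta y_k+\gamma y_k^2$ is stable with non-negative coefficients. A real stable quadratic has $\beta^2\geq4\alpha\gamma$, so
\[
\inf_{y_k>0}\frac{g_{k-1}}{y_k}=\beta+2\epsilon\sqrt{\alpha\gamma}\leq(1+\epsilon)g_k.
\]
Thus $c_0\leq(1+\epsilon)^nc_n$. Here $c_n$ is the sum on the right hand side of the lemma. In $g_0$ the term $(I,J)$ has acquired the factor $\epsilon^{|I\triangle J|}\geq\epsilon^{2(n-|I|)}$. Substituting $y_k=e^{-2h(k)}$ shows that $c_0$ is at least the left hand side.
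\end{proof}

\end{document}
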